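# Sharp support convergence and Ginibre universality in the single ring theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A=UTV$, where $U,V$ are independent Haar unitary matrices and $T$ is deterministic. Guionnet and Zeitouni gave sufficient conditions for the spectrum of $A$ to converge to an annulus. We give necessary and sufficient conditions. We also determine the exact rate of convergence of the spectral radius and prove that its fluctuations are Gumbel. Finally, we show that the local eigenvalue statistics, at the edge and in the bulk, are those of the complex Ginibre ensemble. The bulk result needs only weak convergence of the singular value distribution.

## 1. Introduction

Let $T=T_n=\operatorname{diag}(\sqrt{t_1},\dots,\sqrt{t_n})\neq0$ be deterministic. Let $U,V$ be independent and Haar distributed on $\mathcal U(n)$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A=UTV$. Put
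$$a_n^{-2}=\frac1n\sum_i t_i^{-1},\qquad b_n^2=\frac1n\sum_i t_i,$$
with $a_n=0$ if $T$ is singular. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the unnormalized Hilbert–Schmidt norm. A random $T$ independent of $U,V$ is handled by conditioning.

### 1.1 Previous results

The single ring theorem of Guionnet, Krishnapur and Zeitouni [GKZ] identifies the limiting eigenvalue distribution of $A$. Its hypotheses were weakened by Rudelson and Vershynin [RV] and by Basak and Dembo [BD].

Guionnet and Zeitouni [GZ] proved that the spectrum converges to the support $\{a\le|z|\le b\}$ of the limit. They assume the hypotheses of [GKZ], which include a bound on $\|T\|$ and a regularity condition on its Stieltjes transform. They also assume that $a_n\to a$, that $b_n\to b$, and that $\|T^{-1}\|$ is bounded if $a>0$.

The best quantitative result I know is due to Benaych-Georges [B1]. For bounded $\|T\|$, $b_n$ of order one and small $\delta$, he proved
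$$\mathbb P(\max_j|\lambda_j|>b_n+\delta)\le Cn^{4/3}e^{-n^{1/6}\delta/C}.$$
This bounds the overshoot of the spectral radius by the order $n^{-1/6}\log n$.

Inside the ring, local laws were proved in [B2] and, down to scale $n^{-1/2+\varepsilon}$, by Bao, Erdős and Schnelli [BES]. Exact finite-$n$ formulas appear in [WF] and [KK].

Gumbel fluctuations are known for special determinantal ensembles, such as Ginibre matrices [Ri] and truncated unitary matrices [JQ, GQ]. For matrices with i.i.d. entries, Gumbel fluctuations and local universality are known [CEX, CES, MO]. To my knowledge, neither was known for $UTV$ with general $T$.

### 1.2 New results

Suppose $a_n\to a$ and $b_n\to b\in(0,\infty)$. Let $d_n$ be the Hausdorff distance between the spectrum of $A$ and $\{a\le|z|\le b\}$. For a sequence $\omega_n\ge1$, consider the condition
$$\omega_n\|T\|^2=o(n)\quad\text{and}\quad
\begin{cases}\omega_n\|T^{-1}\|^2=o(n)&\text{if }a>0,\\ \sum_i(\omega_n+nt_i)^{-1}\to\infty&\text{if }a=0.\end{cases}\tag{1}$$

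**Theorem 1 (support).**

(a) $d_n\to0$ in probability **if and only if** (1) holds with $\omega_n=1$.

(b) Condition (1) implies $\omega_n^{-1}\log\mathbb P(d_n>\varepsilon)\to-\infty$ for every $\varepsilon>0$. In particular, if (1) holds with $\omega_n=\log n$, then $d_n\to0$ almost surely.

(c) There are absolute constants $C,c>0$ such that, for all $n$, all $T$ and $0<\delta\le1$,
$$\mathbb P\big(\max_j|\lambda_j|^2>(1+\delta)b_n^2\big)\le C\delta^{-2}\exp\big(-c\delta^2\|T\|_{\rm HS}^2/\|T\|^2\big).$$

The singular values need not have a limiting distribution. Under the hypotheses of [GZ], condition (1) holds for every $\omega_n=o(n)$. Thus (b) contains their theorem and, for deterministic $T$, gives $\mathbb P(d_n>\varepsilon)\le e^{-c_\varepsilon n}$ for large $n$.

Say that random points $w_1,\dots,w_n\in\mathbb C$ *have limiting kernel $K$* if, for every $p\ge1$ and $F\in C_c(\mathbb C^p)$,
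$$\mathbb E\sum_{j_1,\dots,j_p\text{ distinct}}F(w_{j_1},\dots,w_{j_p})\to\int_{\mathbb C^p}F(w)\det[K(w_i,w_j)]_{i,j\le p}\,dw .$$
The Ginibre kernels are
$$K_{\rm bulk}(w,w')=\frac1\pi e^{w\bar w'-|w|^2/2-|w'|^2/2},\qquad K_{\rm edge}(w,w')=\frac12\operatorname{erfc}\Big(\frac{w+\bar w'}{\sqrt2}\Big)K_{\rm bulk}(w,w').$$

**Theorem 2 (edge).** Let $D=\|T^2-b_n^2I\|_{\rm HS}$, and assume
$$\|T\|^2(\log n)^{3/2}=o(D).\tag{2}$$
Put $h=nb_n^2/D$ and $\gamma=\log (h^2)-2\log\log (h^2)-\log(2\pi)$. Then $h\to\infty$ and the following hold.

(a) The points $2h\sqrt\gamma\,(|\lambda_j|/b_n-1)-\gamma$ converge in law, on $(-\infty,\infty]$, to the Poisson process of intensity $e^{-x}dx$. In particular,
$$\max_j|\lambda_j|=b_n\Big(1+\frac{\sqrt\gamma}{2h}+\frac{G_n}{2h\sqrt\gamma}\Big),\qquad \mathbb P(G_n\le x)\to e^{-e^{-x}}.$$

(b) The points $h(\lambda_j/b_n-1)$ have limiting kernel $K_{\rm edge}$.

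Suppose $\|T\|$ is bounded and the empirical variance of the $t_i$ is bounded below, as in [GZ]. Then $D\asymp h\asymp\sqrt n$ and (2) holds, so the overshoot of the spectral radius has exact order $\sqrt{(\log n)/n}$. Applied to $A^{-1}=V^*T^{-1}U^*$, the theorem describes the inner edge whenever $T^{-1}$ satisfies (2).

For the bulk, let $\Theta$ be a probability measure on $[0,\infty)$ that is not a point mass. For $y>0$ define
$$m_\Theta=\int\frac{t\,d\Theta(t)}{t+y},\quad v_\Theta=\int\frac{ty\,d\Theta(t)}{(t+y)^2},\quad \hat v_\Theta=m_\Theta(1-m_\Theta),\quad\rho_\Theta=\frac{y\,m_\Theta}{1-m_\Theta}.$$
Jensen's inequality gives $0<v_\Theta<\hat v_\Theta$, and differentiation gives
$$\frac{dm_\Theta}{d\log y}=-v_\Theta,\qquad\frac{d\log\rho_\Theta}{d\log y}=1-\frac{v_\Theta}{\hat v_\Theta}.\tag{3}$$
So $\rho_\Theta$ increases strictly from $a_\Theta^2=(\int t^{-1}d\Theta)^{-1}\ge0$ to $b_\Theta^2=\int t\,d\Theta\le\infty$.

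The single ring law [HL, HS] is the rotation invariant probability measure $\mu_\Theta$ with $\mu_\Theta(|z|^2\le\rho_\Theta(y))=1-m_\Theta(y)$. By (3), its density at $|z|^2=\rho_\Theta(y)$ is
$$f_\Theta(z)=\frac1{\pi|z|^2}\Big(\frac1{v_\Theta(y)}-\frac1{\hat v_\Theta(y)}\Big)^{-1}.$$

**Theorem 3 (bulk).** Assume only that $\frac1n\sum_i\delta_{t_i}\to\Theta$ weakly.

(a) Almost surely, $\frac1n\sum_j\delta_{\lambda_j}\to\mu_\Theta$ weakly.

(b) If $a_\Theta<|z|<b_\Theta$, the points $\sqrt{\pi nf_\Theta(z)}\,(\lambda_j-z)$ have limiting kernel $K_{\rm bulk}$.

No moment assumption and no bound on $\|T\|$ or $\|T^{-1}\|$ is needed.

### 1.3 Method and credit

We avoid Hermitization and express the eigenvalue statistics through the diagonal of the QR decomposition of $A$.

Lemma 4 is a probabilistic reformulation of the structure found by Kieburg and Kösters [KK], and it extends Kostlan's theorem [Ko]. Gorin and Sun [GS] studied the same diagonal through spherical functions, for a different purpose. The reduction to one-variable functions in Lemma 6(d) is of the kind used there. The main further tools are the identities in Lemma 6(b),(c), the angular bound in Lemma 5, and Proposition 8.

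The method is specific to the unitary group, and nothing is claimed for the orthogonal group.

## 2. Exact identities

The unordered spectrum is uniformly continuous in $(U,T,V)$ on compact sets. Our asymptotic hypotheses and conclusions are therefore unaffected by sufficiently small, $n$-dependent perturbations of $T$. The bound in Theorem 1(c) also passes to limits. **We assume from now on that the $t_i$ are positive and distinct.**

Let $H=A^*A=V^*T^2V$, and let $H_{[k]}$ be its upper left $k\times k$ block. Define the *pivots*
$$x_k=\det H_{[k]}/\det H_{[k-1]},\qquad1\le k\le n.$$
Thus $x_k$ is the squared distance from column $k$ of $A$ to the span of the earlier columns. The QR decomposition of $A$ has diagonal $(\sqrt{x_k})$.

We write $\mathcal E_1,\mathcal E_2,\dots$ for independent standard exponential variables. Since a column of $V$ is uniform on the sphere,
$$x_1\overset d=\sum_i t_i\mathcal E_i\Big/\sum_i\mathcal E_i.\tag{4}$$

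Let $\theta_1,\dots,\theta_n$ be independent uniform angles, independent of $x$, and set $\zeta_k=\sqrt{x_k}e^{\mathrm i\theta_k}$. Write $\Delta(z)=\det[z_j^{n-k}]_{j,k\le n}$.

**Lemma 4.**

(a) The multiset of eigenvalues has the law of $\{\sqrt{x_k}e^{\mathrm i\vartheta_k}\}_{k\le n}$, where, given $x$, the vector $\vartheta$ has density proportional to $|\Delta(\sqrt xe^{\mathrm i\vartheta})|^2$. In particular, $\{|\lambda_j|^2\}\overset d=\{x_k\}$ as multisets.

(b) For continuous $F:\mathbb C^p\to\mathbb C$,
$$\mathbb E\sum_{j_1,\dots,j_p\text{ distinct}}F(\lambda_{j_1},\dots,\lambda_{j_p})=\sum_{k_1,\dots,k_p\text{ distinct}}\mathbb E\Big[F(\zeta_{k_1},\dots,\zeta_{k_p})\det\big[\zeta_{k_i}^{\,k_i-k_j}\big]_{i,j\le p}\Big].$$

*Proof.* Put $\operatorname{per}(x)=\sum_{\sigma\in S_n}\prod_jx_j^{n-\sigma(j)}$. This equals $\mathbb E[|\Delta(\zeta)|^2\mid x]$. We show that, for continuous symmetric $\Phi$ on $\mathbb C^n$,
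$$\mathbb E\Phi(\lambda)=\mathbb E\Big[\Phi(\zeta)\frac{|\Delta(\zeta)|^2}{\operatorname{per}(x)}\Big]=\mathbb E\big[\Phi(\zeta)\det[\zeta_j^{\,j-k}]_{j,k\le n}\big].\tag{5}$$

First replace $A$ by a matrix with a continuous bi-unitarily invariant density $f$, compactly supported in $GL_n(\mathbb C)$. Let
$$g(z)=\int f(\operatorname{diag}(z)+N)\,dN,$$
where $N$ ranges over strictly upper triangular matrices. Invariance under diagonal unitaries shows that $g$ depends only on the $|z_k|$.

By the Jacobian of the Schur decomposition, the eigenvalues in uniformly random order have density proportional to $|\Delta(z)|^2g(z)$. In particular, $g$ is symmetric. By the Jacobian of the QR (equivalently, Cholesky) decomposition, $\zeta$ has density proportional to $g(z)\prod_k|z_k|^{2(n-k)}$. Both Jacobians are classical; see [KK, §2.1].

Symmetry of $\Phi g$ and antisymmetry of $\Delta$ give
$$\frac1{n!}\int\Phi g|\Delta|^2=\int\Phi g\,\frac{|\Delta|^2}{\operatorname{per}(|z|^2)}\prod_k|z_k|^{2(n-k)}=\int\Phi g\,\Delta\prod_k\bar z_k^{\,n-k}.$$
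Also $\Delta(z)\prod_k\bar z_k^{\,n-k}=\det[z_j^{j-k}]\prod_k|z_k|^{2(n-k)}$. This proves (5) up to a constant, and $\Phi=1$ shows that the constant is one.

For fixed $T$, apply this to $U(T+\varepsilon G)V$, where $G$ is independent and has a continuous compactly supported density. Let $\varepsilon\to0$. All integrands in (5) are continuous and bounded near the compact set of matrices $UTV$, so (5) persists.

The first equality in (5) is (a). For (b), use the second equality. Averaging over an angle $\theta_j$ that does not occur in $F$ turns row $j$ of the determinant into the $j$th unit vector. ∎

**Lemma 5.** Condition on $x$, and let $S\subset\{1,\dots,n\}$ be nonempty. For $\ell\ge1$, the sum $Z_\ell=\sum_{k\in S}e^{\mathrm i\ell\vartheta_k}$ satisfies
$$\mathbb E\exp\big(|Z_\ell|^2/(2^{\ell+1}|S|)\big)\le2.$$
Consequently, for each arc $I$ of positive length there are $C,c>0$, depending only on $I$, such that
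$$\mathbb P(\vartheta_k\notin I\text{ for all }k\in S)\le Ce^{-c|S|}.$$

*Proof.* Write $\Delta=\sum_\sigma c_\sigma e^{\mathrm i\sigma\cdot\vartheta}$, where $\sigma$ runs over the rearrangements of $(0,\dots,n-1)$. Then $Z_\ell^p\Delta$ is a sum of terms $c_\sigma e^{\mathrm i\alpha\cdot\vartheta}$, indexed by $\sigma$ and $(k_1,\dots,k_p)\in S^p$, where
$$\alpha=\sigma+\ell(\mathbf e_{k_1}+\dots+\mathbf e_{k_p}).$$

Fix an $\alpha$ that occurs, and sort its coordinates as $\alpha_{(0)}\le\dots\le\alpha_{(n-1)}$. The numbers $d_j=\alpha_{(j)}-j$ are nonnegative and sum to $p\ell$. Choosing the coordinates of $\sigma$ in this order shows that at most $\prod_j(d_j+1)\le2^{p\ell}$ rearrangements satisfy $\sigma\le\alpha$ coordinatewise. Each determines $(k_1,\dots,k_p)$ up to order. So each frequency occurs at most $p!\,2^{p\ell}$ times.

Parseval's identity and Cauchy–Schwarz now give $\mathbb E|Z_\ell|^{2p}\le p!\,(2^\ell|S|)^p$. Summing the exponential series proves the first claim.

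For the second, fix a real trigonometric polynomial with mean $1$ that is nonpositive outside $I$. If no $\vartheta_k$ with $k\in S$ lies in $I$, its sum over these angles is nonpositive. This forces $|Z_\ell|\ge c|S|$ for one of finitely many $\ell$. Apply Markov's inequality. ∎

Let $\xi_1,\dots,\xi_n$ be i.i.d., independent of $A$, with $\mathbb P(\xi_i>y)=1/(1+y)$ for $y\ge0$. Let $Y_k$ be the $k$th largest of the $t_i\xi_i$, and $\hat Y_k$ the $k$th largest of the $\xi_i$. Then
$$\{Y_k>y\}=\{N(y)\ge k\},\qquad N(y)=\#\{i:t_i\xi_i>y\}.$$
The count $N(y)$ is a sum of independent Bernoulli variables with means $t_i/(t_i+y)$. Let $e_k$ be the $k$th elementary symmetric polynomial in the $t_i$, and put $\phi_k(s)=\mathbb Ex_k^s$.

**Lemma 6.**

(a) $x_{k+1}$ is stochastically dominated by $x_k$.

(b) $\mathbb Ex_k^k=e_k/\binom nk$. Hence $(\mathbb Ex_k^k)^{1/k}$ is nonincreasing in $k$ and is at most $b_n^2$.

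(c) $x_k\hat Y_k\overset d=Y_k$.

(d) Let $k_1,\dots,k_p$ be distinct. Let $s_i$ be real, with the $s_i-k_i$ distinct and all $s_{ij}:=s_i-k_i+k_j$ nonzero. Then
$$\mathbb E\prod_{i\le p}x_{k_i}^{s_i}=\frac{\det[\phi_{k_j}(s_{ij})/s_{ij}]}{\det[1/s_{ij}]}.$$

*Proof.* (a) The pivot $x_{k+1}$ is at most the squared distance from column $k+1$ to the span of the first $k-1$ columns. The columns are exchangeable, so this has the law of $x_k$.

For the other parts we use the Gelfand–Naimark formula (see [KK, §2], [GS], or [He, Ch. IV]). For distinct real $\alpha_1,\dots,\alpha_n$, it states that
$$\mathbb E\prod_kx_k^{\alpha_k-(n-k)}=\frac{\det[t_i^{\alpha_k}]}{\det[t_i^{n-k}]}\cdot\frac{\Delta(n-1,\dots,0)}{\Delta(\alpha)}.\tag{6}$$

(b) The right side of (6) is symmetric in $\alpha$. Start from $(n-1,\dots,0)$. Adding $k$ to coordinate $k$ gives the same set of numbers as adding $1$ to each of the first $k$ coordinates. Hence
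$$\mathbb Ex_k^k=\mathbb E[x_1\cdots x_k]=\mathbb E\det H_{[k]}.$$
The $\binom nk$ principal minors of order $k$ are identically distributed and sum to $e_k$. The last assertion is Maclaurin's inequality.

(d) Let $c_k(\beta)$ be the coefficient of $t^{n-k}$ in the polynomial of degree less than $n$ that interpolates $t^\beta$ at $t_1,\dots,t_n$. Let
$$\ell_k(\beta)=\frac{\Pi(\beta)}{\Pi'(n-k)(\beta-n+k)},\qquad\Pi(\beta)=\beta(\beta-1)\cdots(\beta-n+1),$$
be the Lagrange polynomials for the nodes $n-1,\dots,0$. Put $\beta_i=n-k_i+s_i$. Cramer's rule, applied to both ratios in (6), gives
$$\mathbb E\prod_ix_{k_i}^{s_i}=\det[c_{k_j}(\beta_i)]\big/\det[\ell_{k_j}(\beta_i)].$$
For $p=1$ this reads
$$c_k(\beta)=\ell_k(\beta)\,\phi_k(\beta-n+k).\tag{7}$$
Substitute (7), and cancel the row factors $\Pi(\beta_i)$ and the column factors $\Pi'(n-k_j)$. This proves (d) for noninteger $s_i$. The remaining cases follow by continuity.

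(c) Let $l=n-k$ and $0<s<1$. We have
$$t^{l+s}=\frac{\sin\pi s}\pi\int_0^\infty y^{s-1}\frac{t^{l+1}}{t+y}\,dy.$$
With $P(t)=\prod_i(t_i-t)$, the interpolating polynomial of $t^{l+1}/(t+y)$ is
$$\frac{t^{l+1}-(-y)^{l+1}P(t)/P(-y)}{t+y}.$$
Expanding at $t=0$ shows that its coefficient of $t^l$ is
$$\frac{\sum_{j\le l}e_{n-j}y^j}{\prod_i(t_i+y)}=\mathbb P(N(y)\ge k)=\mathbb P(Y_k>y).$$
Thus $c_k(l+s)=\frac{\sin\pi s}{\pi s}\mathbb EY_k^s$. By (7), the ratio $\mathbb EY_k^s/\mathbb Ex_k^s$ does not depend on $T$. Letting $T\to I$ identifies it as $\mathbb E\hat Y_k^s$. The Mellin transforms of $x_k\hat Y_k$ and $Y_k$ therefore agree on $(0,1)$, so their laws agree. ∎

Define the finite-$n$ quantities
$$m(y)=\sum_i\frac{t_i}{t_i+y},\quad v(y)=\sum_i\frac{t_iy}{(t_i+y)^2},\quad\hat v=\frac{m(n-m)}n,\quad\rho=\frac{ym}{n-m}.$$
Here $m$ and $v$ are the mean and variance of $N(y)$, and $v\le\hat v\le\min(m,n-m)$. The identities (3) hold for these functions, and $\rho$ increases from $a_n^2$ to $b_n^2$.

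**Lemma 7.** If $0<\delta\le1$ and $|k-m(y)|\le\delta v(y)/4$, then
$$\mathbb P\Big(\Big|\log\frac{Y_k}y\Big|>\delta\Big)\le2e^{-\delta^2v(y)/100},\qquad\mathbb P\Big(\Big|\log\frac{x_k}{\rho(y)}\Big|>2\delta\Big)\le4e^{-\delta^2v(y)/100}.$$

*Proof.* We have $|dv/d\log y|\le v$. Hence $v(ye^{\pm\delta})\le e\,v(y)$ and $|m(ye^{\pm\delta})-m(y)|\ge\delta v(y)/2$. The first event therefore forces one of the counts $N(ye^{\pm\delta})$ to deviate from its mean by at least $\delta v(y)/4$, in a specified direction. Bernstein's inequality gives the first bound.

This argument also applies when all $t_i$ equal $1$. At the point $y/\rho(y)=(n-m)/m$, the count then has mean $m$ and variance $\hat v\ge v$. So the same bound holds for $\log(\hat Y_k\rho(y)/y)$. Now write $x_k=(x_k\hat Y_k)/\hat Y_k$, and use Lemma 6(c) and a union bound. ∎

## 3. Proof of Theorem 1

**Part (c).** Normalize $b_n=1$. Put $M=\|T\|^2\ge1$ and $R=n/M$. By (4),
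$$\mathbb P(x_1>1+\delta)=\mathbb P\Big(\sum_i c_i(\mathcal E_i-1)>n\delta\Big),\qquad c_i=t_i-1-\delta.$$
Since $|c_i|\le2M$ and $\sum c_i^2\le nM$, Bernstein's inequality for exponential variables bounds this by $e^{-c\delta^2R}$.

Use Lemma 6(a) for $k\le R$. For $k>R$, use Lemma 6(b) and Markov's inequality. This gives
$$\mathbb P(\max_kx_k>1+\delta)\le Re^{-c\delta^2R}+\sum_{k>R}(1+\delta)^{-k}\le C\delta^{-2}e^{-c'\delta^2R}.$$
Lemma 4(a) completes the proof.

**Part (b).** Call an event *negligible* if $\omega_n^{-1}$ times the logarithm of its probability tends to $-\infty$. Apply (c) to $A$, and also to $A^{-1}$ if $a>0$. This shows that having an eigenvalue at distance more than $\varepsilon$ from the annulus is negligible. It remains to show that the annulus is filled.

If $a=b$, apply Lemma 5 with $S=\{1,\dots,n\}$ to finitely many short arcs. This suffices because (1) implies $\omega_n=o(n)$.

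Suppose $a<b$, and fix $r\in(a,b)$. For large $n$, choose $y=y_n$ with $\rho(y)=r^2$. We claim that
$$v(y)/\omega_n\to\infty.\tag{8}$$
Cauchy–Schwarz gives $m^2\le nb_n^2v/y$. Since $m=nr^2/(r^2+y)$, it follows that $v\ge cn\min(y,1/y)$. It therefore suffices to show that $n/y$ and $ny$ are both much larger than $\omega_n$.

First,
$$r^2\ge\frac{ym}n\ge\frac{b_n^2}{1+\|T\|^2/y}.$$
As $r<b$, this gives $y\le C\|T\|^2$, so $n/(y\omega_n)\to\infty$. Next,
$$r^{-2}\ge\frac{n-m}{ny}=\sum_i\frac1{nt_i+ny}\ge\frac{a_n^{-2}}{1+y\|T^{-1}\|^2}.$$
If $a>0$, this gives $y\ge c\|T^{-1}\|^{-2}$, so $ny/\omega_n\to\infty$. If $a=0$ and $ny/\omega_n$ were bounded along a subsequence, the sum in the last display would diverge by (1), which is impossible. This proves (8).

Fix $\delta\in(0,1]$ and an arc $I$. Take $S=\{k:|k-m|\le\delta v/4\}$. This is a subset of $\{1,\dots,n\}$ of size comparable to $\delta v$. By Lemmas 5 and 7, with probability at least $1-Ce^{-cv}$ there is an eigenvalue in
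$$\{z:\ re^{-\delta}\le|z|\le re^\delta,\ \arg z\in I\}.$$
The exceptional event is negligible by (8). A union bound over finitely many small sectors proves (b), and hence sufficiency in (a).

**Necessity in (a).** Suppose $\|T\|^2\ge\varepsilon n$ along a subsequence. By (4), $x_1$ stochastically dominates $\varepsilon n\mathcal E_1/\sum_i\mathcal E_i$, which converges in law to $\varepsilon\mathcal E_1$. So the spectral radius exceeds $2b$ with probability bounded below, and $d_n\not\to0$. If $a>0$, the same argument for $A^{-1}$ shows that $\|T^{-1}\|^2=o(n)$ is necessary.

Finally, suppose $a=0$ and $\sum_i(1+nt_i)^{-1}\le B$ along a subsequence, where $B\ge1$. Put $\varepsilon=1/(8eB)$. Let $1/(4\varepsilon)\le j\le n/4$, and set $k=n+1-j$ and $q=4j/n$.

The number of $i$ with $\xi_i\le q$ is binomial with mean at least $2j$, and $j\ge4$. So $\mathbb P(\hat Y_k\le q)\ge1/2$ by Chebyshev's inequality. The expected number of $i$ with $t_i\xi_i\le\varepsilon q$ is
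$$\sum_i\frac{4\varepsilon j}{4\varepsilon j+nt_i}\le4\varepsilon jB.$$
Lemma 6(c) and a union bound over sets of $j$ indices give
$$\mathbb P(x_k\le\varepsilon)\le2\,\mathbb P(Y_k\le\varepsilon q)\le2\,\frac{(4\varepsilon jB)^j}{j!}\le2^{1-j}.$$
For $j>n/4$, Lemma 6(a) gives the bound $2^{1-\lfloor n/4\rfloor}$.

Summing over $j$ shows that the expected number of eigenvalues in $\{|z|^2\le\varepsilon\}$ stays bounded. Convergence of the spectrum to the disc of radius $b$ would force this number to tend to infinity in probability. ∎

## 4. From pivots to local statistics

Let $h=h_n\to\infty$ and $\kappa=\kappa_n\in\mathbb R$. Set
$$u_k=(k-\kappa)/h,\qquad X_k=h\log x_k.$$
Assume $(n-\kappa)/h\to\infty$. In the *bulk case*, assume $\kappa/h\to\infty$ and put $J=\mathbb R$. In the *edge case*, take $\kappa=0$ and put $J=(0,\infty)$.

**Proposition 8.** Suppose the following two conditions hold.

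- **(G)** Whenever $u_{k_1},\dots,u_{k_p}$ converge to distinct points $\tau_1,\dots,\tau_p\in J$, the vector $(X_{k_i})$ converges in law to independent normal variables $\mathcal N(-\tau_i,1)$.
- **(T)** For all $R,C>0$ there is $u_*$ such that, for all large $n$, we have $\mathbb P(|X_k|\le R)\le e^{-C|u_k|}$ whenever $|u_k|\ge u_*$.

Then the points $h(\lambda_j-1)$ have limiting kernel $K_{\rm bulk}$ in the bulk case and $K_{\rm edge}$ in the edge case.

*Proof.* In Lemma 4(b), write $\zeta_{k_i}=e^{w_i/h}$ with $w_i=X_{k_i}/2+\mathrm i\beta_i$ and $|\beta_i|\le\pi h$. The expectation to be computed becomes
$$\frac1{(2\pi h)^p}\sum_{k_1,\dots,k_p\text{ distinct}}\mathbb E\int F\big((h(e^{w_i/h}-1))_{i\le p}\big)\det\big[e^{w_i(u_{k_i}-u_{k_j})}\big]\,d\beta.\tag{9}$$
For large $n$, the integrand vanishes unless all $|w_i|\le R$, where $R$ depends only on $F$.

Consider the terms with $\max_i|u_{k_i}|>u_*$, and group them by an index attaining the maximum. Their total is at most
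$$C_Fh^{-p}\sum_{k:|u_k|>u_*}(2h|u_k|+1)^{p-1}e^{2pR|u_k|}\,\mathbb P(|X_k|\le2R).$$
By (T), this tends to zero as $n\to\infty$ and then $u_*\to\infty$.

Write the remaining sum as the integral of a bounded step function of $\tau$. By (G) and dominated convergence, (9) tends to
$$\int_{\mathbb C^p}F(w)\int_{J^p}\prod_i\frac{e^{-(2\operatorname{Re}w_i+\tau_i)^2/2}}{\pi\sqrt{2\pi}}\det\big[e^{w_i(\tau_i-\tau_j)}\big]\,d\tau\,dw.$$
Extract $e^{w_i\tau_i}$ from row $i$, and use
$$-\tfrac12(2\operatorname{Re}w+\tau)^2+w\tau=-2(\operatorname{Re}w)^2-\bar w\tau-\tfrac12\tau^2.$$
Integrating $\tau_j$ inside column $j$ turns the inner integral into
$$\prod_i\frac{e^{-2(\operatorname{Re}w_i)^2}}\pi\,\det\Big[\int_Je^{-(w_i+\bar w_j)\tau-\tau^2/2}\frac{d\tau}{\sqrt{2\pi}}\Big].$$
With $s=w_i+\bar w_j$, the entry equals $e^{s^2/2}$ in the bulk case and $\frac12e^{s^2/2}\operatorname{erfc}(s/\sqrt2)$ in the edge case. Since $\frac12(w^2+\bar w^2)-2(\operatorname{Re}w)^2=-|w|^2$, we obtain the claimed determinant. ∎

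## 5. Proof of Theorem 2

Let $\Psi(u)=\mathbb P(\mathcal N(0,1)>u)$. We need the following form of Cramér's moderate deviation estimate.

**Lemma 9.** Let $\sum c_j^2=1$, $\max|c_j|\le\eta$, and $Z=\sum c_j(\mathcal E_j-1)$. Then $\mathbb P(Z>u)/\Psi(u)\to1$ uniformly as $\eta(1+|u|)^3\to0$.

*Proof.* By changing signs and taking complements, we may assume $u\ge0$. We have $\log\mathbb Ee^{uZ}=u^2/2+O(\eta u^3)$.

Under the law tilted by $e^{uZ}$, the $\mathcal E_j$ are independent exponentials with means $(1-uc_j)^{-1}$. So $Z$ has mean $u+O(\eta u^2)$ and variance $1+O(\eta u)$. By the Berry–Esseen theorem, $Z-u$ is then within Kolmogorov distance $O(\eta(1+u^2))$ of $\mathcal N(0,1)$.

The function $s\mapsto e^{-us}\mathbf 1_{s>0}$ has total variation at most $2$. Undoing the tilt therefore gives
$$\mathbb P(Z>u)=e^{-u^2/2+O(\eta u^3)}\big(e^{u^2/2}\Psi(u)+O(\eta(1+u^2))\big).$$
The claim follows because $e^{u^2/2}\Psi(u)\asymp(1+u)^{-1}$. ∎

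Normalize $b_n=1$, so that $h=n/D$. Put $M=\|T\|^2\ge1$ and $\eta=M/D$. Since $D^2\le nM$,
$$1/h\le\eta,\qquad h/n=1/D\le\eta,\qquad1/n\le\eta^2.$$
In particular, $h\to\infty$. Put $L=\sqrt{\log h}$ and $k_*=\lfloor Lh\rfloor$. Condition (2) gives $\eta L^3\to0$. For $k\le k_*$ we have $n_k:=n-k+1=n(1+O(\eta L))$.

### Step 1: Schur complements

Let $H_k$ be the $n_k\times n_k$ Schur complement of $H_{[k-1]}$ in $H$. Then $H_1=H$, $0<H_k\le M$, and
$$H_k=\begin{pmatrix}x_k&g^*\\g&B\end{pmatrix}\quad\Longrightarrow\quad H_{k+1}=B-gg^*/x_k.$$
Define
$$S_k=\operatorname{Tr}(H_k-I),\qquad Q_k=\operatorname{Tr}(H_k-I)^2,\qquad W_k=(x_k-1)^2+|g|^2.$$
We have $S_1=0$ and $Q_1=D^2$. Direct computation gives
$$S_{k+1}=S_k-\frac{x_k-1+W_k}{x_k},\tag{10}$$
$$Q_{k+1}-Q_k=-(x_k-1)^2-2|g|^2-\frac{2g^*(B-I)g}{x_k}+\frac{|g|^4}{x_k^2}.$$
Since $|g|^2/x_k\le\|B\|\le M$ and $\|B-I\|\le M$, we get
$$|Q_{k+1}-Q_k|\le8MW_k\qquad\text{if }x_k\ge1/2.\tag{11}$$

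Let $\mathcal F_k$ be generated by $(x_j,W_j)_{j<k}$ and the spectra of $H_1,\dots,H_k$. For unitary $O$, conjugating $H$ by $I_{k-1}\oplus O$ preserves its law, fixes these variables, and conjugates $H_k$ by $O$. So $H_k$ is unitarily invariant given $\mathcal F_k$.

Let $\mu_j$ be the eigenvalues of $H_k$. Given $\mathcal F_k$, we therefore have
$$(x_k,W_k)\overset d=\Big(\sum_jp_j\mu_j,\ \sum_jp_j(\mu_j-1)^2\Big),\qquad p_j=\mathcal E_j\Big/\sum_{i\le n_k}\mathcal E_i.$$
Since $\mathbb Ep_ip_j\le2/n_k^2$, it follows that
$$\mathbb E[W_k\mid\mathcal F_k]=Q_k/n_k,\qquad\mathbb E[W_k^2\mid\mathcal F_k]\le2(Q_k/n_k)^2.\tag{12}$$

Put $\varepsilon_n=(\eta L^3)^{1/2}+h^{-1/4}$. Call $k\le k_*$ *good* if
$$|S_k/D+k/h|\le\varepsilon_n/L,\qquad|Q_k/D^2-1|\le\varepsilon_n/L^2.$$
This event belongs to $\mathcal F_k$. We claim that, uniformly over good $k$ and $|q|\le3L$, with deterministic error bounds,
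$$\begin{aligned}\mathbb P(h(x_k-1)>q\mid\mathcal F_k)&=(1+o(1))\,\Psi(q+k/h),\\ \mathbb P(h(x_k-1)<q\mid\mathcal F_k)&=(1+o(1))\,\Psi(-q-k/h).\end{aligned}\tag{13}$$
Indeed, these events are determined by the sign of $\sum c_j\mathcal E_j$, where $c_j=\mu_j-1-q/h$. We have $|c_j|\le2M$, and
$$\sum c_j=S_k-n_kq/h=-D\big(q+k/h+o(1/L)\big),$$
$$\sum c_j^2=Q_k-2qS_k/h+n_kq^2/h^2=Q_k+O(D^2L^2/n)=D^2\big(1+o(L^{-2})\big).$$
So (13) follows from Lemma 9.

### Step 2: all $k\le k_*$ are good with high probability

Let $\sigma$ be the first index that is not good, with $\sigma=k_*+1$ if there is none. By (13), outside an event of probability $O(k_*\Psi(2L))=o(1)$,
$$|x_k-1|\le3L/h\qquad\text{for all }k<\sigma.\tag{14}$$
Note that $D^2/n=D/h$. By (12) and Doob's inequality for the stopped martingale, outside an event of probability $O(Lh^{-1/3})$,
$$\Big|\sum_{j<k}(W_j-Q_j/n_j)\Big|\le Dh^{-1/3}\qquad\text{for all }k\le\sigma.\tag{15}$$

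Assume (14) and (15), and let $k\le\min(\sigma,k_*)$. Then $\sum_{j<k}W_j=O(LD)$, so (11) gives
$$Q_k=D^2(1+O(\eta L)).$$
The same estimate holds at all earlier indices. Substituting it into (15) gives $\sum_{j<k}W_j=D\big(k/h+O(\eta L^2+h^{-1/3})\big)$. By (10) and (14),
$$S_k/D=-k/h+O(\eta L^2+h^{-1/3}).$$
The errors for $Q_k/D^2$ and $S_k/D$ are $o(\varepsilon_n/L^2)$ and $o(\varepsilon_n/L)$ respectively. So $k$ is good when $n$ is large. Hence $\mathbb P(\sigma>k_*)\to1$.

### Step 3: proof of (a)

Put $\Gamma_k=h\sqrt\gamma\,(x_k-1)-\gamma$. For fixed real $s$, the event $\Gamma_k>s$ is $h(x_k-1)>q$, where $q=\sqrt\gamma+s/\sqrt\gamma\sim\sqrt2L$.

By Lemma 6(b), late indices do not contribute:
$$\sum_{k>k_*}\mathbb P(\Gamma_k>s)\le\sum_{k>k_*}(1+q/h)^{-k}=h^{1-\sqrt2+o(1)}\to0.$$
For the early indices, the definition of $\gamma$ gives
$$\sum_{k\le k_*}\Psi(q+k/h)=h\int_q^\infty\Psi(u)\,du+o(1)=(1+o(1))\frac{he^{-q^2/2}}{\sqrt{2\pi}\,q^2}+o(1)\to e^{-s}.\tag{16}$$

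Let $f\ge0$ be a step function with finitely many steps, vanishing near $-\infty$. Put $\pi_k=\mathbb E[1-e^{-f(\Gamma_k)}\mid\mathcal F_k]$. Successive conditioning gives
$$\mathbb E\prod_{k<\sigma}\frac{e^{-f(\Gamma_k)}}{1-\pi_k}=1.$$
By (13) and (16), we have $\max_{k<\sigma}\pi_k=o(1)$ and $\sum_{k<\sigma}\pi_k=O(1)$ deterministically. On $\{\sigma>k_*\}$, the sum converges uniformly to $\int(1-e^{-f(s)})e^{-s}ds$. Therefore
$$\mathbb E\exp\Big(-\sum_{k\le n}f(\Gamma_k)\Big)\to\exp\Big(-\int(1-e^{-f(s)})e^{-s}\,ds\Big).$$
This is Poisson convergence of the $\Gamma_k$. Replacing $x_k-1$ by $2(\sqrt{x_k}-1)$ shifts each fixed threshold $s$ by $O(\gamma^{3/2}/h)=o(1)$. Lemma 4(a) now gives (a).

### Step 4: proof of (b)

We verify the edge case of Proposition 8. Condition (G) follows from (13) and Step 2 by successive conditioning.

For (T), fix $u_*>0$ and let $l=\lfloor u_*h\rfloor$. In (4), the normalized weights $p_i$ are independent of $\sum\mathcal E_i$. Hence $x_1-1$ has the law of $\mathbb E[\frac1n\sum(t_i-1)\mathcal E_i\mid p]$. Lemma 6(a) and Jensen's inequality give, for large $n$,
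$$\mathbb Ex_l^{2l}\le\mathbb Ee^{2l(x_1-1)}\le\prod_i\Big(1-\frac{2l(t_i-1)}n\Big)^{-1}\le e^{4u_*^2}.$$
The last step uses $\sum(t_i-1)=0$, the bound $lM/n\le u_*\eta\to0$, and $-\log(1-s)\le s+s^2$ for $|s|\le1/2$.

Thus $x_l^l=e^{(l/h)X_l}$ is uniformly integrable, and (G) yields $\mathbb Ex_l^l\to e^{-u_*^2/2}$. By the monotonicity in Lemma 6(b), for large $n$ and all $k\ge l$,
$$\mathbb Ex_k^k\le(\mathbb Ex_l^l)^{k/l}\le e^{-u_*u_k/3}.$$
Markov's inequality gives $\mathbb P(X_k\ge-R)\le e^{-(u_*/3-R)u_k}$. Taking $u_*=3(R+C)$ proves (T). ∎

## 6. Proof of Theorem 3

The functions $m/n$, $v/n$, $\hat v/n$ and $\rho$ converge locally uniformly on $(0,\infty)$ to $m_\Theta$, $v_\Theta$, $\hat v_\Theta$ and $\rho_\Theta$. This follows from weak convergence and equicontinuity.

### Part (a)

Fix $y,\delta>0$, and let $k=\lfloor m(y)\rfloor$. By Lemma 7, Lemma 6(a) and a union bound, with probability at least $1-e^{-cn}$ for large $n$,
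$$x_j\ge e^{-\delta}\rho_\Theta(y)\ \text{ for all }j\le k,\qquad x_j\le e^\delta\rho_\Theta(y)\ \text{ for all }j\ge k.$$
Lemma 4(a) and Borel–Cantelli give almost sure convergence of the radial distribution to that of $\mu_\Theta$.

Next apply Lemma 5 with $S=\{k:x_k\le r^2\}$. It shows that, almost surely,
$$\frac1n\sum_{|\lambda_j|\le r}e^{\mathrm i\ell\arg\lambda_j}\to0$$
for all rational $r$ and all integers $\ell\ne0$. Every subsequential limit is therefore rotation invariant, and (a) follows.

### Part (b)

By rotation and scaling, assume $z=1$. Choose $y_0$ with $\rho_\Theta(y_0)=1$, and $y_n\to y_0$ with $\rho(y_n)=1$. Put
$$\nu=v_\Theta(y_0),\quad\hat\nu=\hat v_\Theta(y_0),\quad\kappa=m(y_n),\quad h^2=\frac n{1/\nu-1/\hat\nu}=\pi nf_\Theta(1).$$
Recall that $0<\nu<\hat\nu$. We verify the bulk case of Proposition 8.

**Order statistics.** Let $(k-\kappa)/\sqrt n\to\alpha\in\mathbb R$. For fixed $s$, the count $N(y_ne^{s/\sqrt n})$ has mean $\kappa-s\nu\sqrt n+o(\sqrt n)$ and variance $(\nu+o(1))n$. The central limit theorem gives
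$$\sqrt n\log(Y_k/y_n)\Rightarrow\mathcal N(-\alpha/\nu,\,1/\nu).\tag{17}$$
Since $\rho(y_n)=1$, we have $n/(1+y_n)=\kappa$. So (17) also holds for $\hat Y_k$, with $\hat\nu$ in place of $\nu$.

We next show that the moment generating functions converge. We have
$$k/n\to m_\Theta(y_0)\in\big(0,\Theta((0,\infty))\big).$$
Hence there are $\varepsilon>0$ and $B>1$ such that, for large $n$, at most $k-\varepsilon n$ of the $t_i$ exceed $B$ and at least $k+\varepsilon n$ exceed $1/B$.

If $Y_k>Be^\delta$, then at least $\varepsilon n$ of the $\xi_i$ exceed $e^\delta$. If $Y_k<e^{-\delta}/B$, then at least $\varepsilon n$ of them are below $e^{-\delta}$. Thus
$$\mathbb P(|\log Y_k|>\log B+\delta)\le2^{n+1}e^{-\varepsilon n\delta}.$$
Use this bound for large $\delta$, Lemma 7 for $\delta\le1$, and monotonicity in $\delta$ in between. We obtain
$$\mathbb P(|\log(Y_k/y_n)|>\delta)\le2e^{-cn\min(\delta,\delta^2)}\qquad\text{for }\delta\ge C/\sqrt n.$$
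The same argument applies to $\hat Y_k$. So in both limits the moment generating functions converge locally uniformly on $\mathbb R$.

By Lemma 6(c), $\phi_k(s)=\mathbb EY_k^s/\mathbb E\hat Y_k^s$ whenever these moments are finite. With our choice of $h$, this yields
$$\phi_k(s)\to e^{((\sigma-\tau)^2-\tau^2)/2}\qquad\text{whenever }s/h\to\sigma\text{ and }u_k\to\tau.\tag{18}$$

**Condition (G).** Let $u_{k_i}\to\tau_i$, with the $\tau_i$ distinct. Choose real $\sigma_i$ such that the $\sigma_i-\tau_i$ are distinct and all $\sigma_i-\tau_i+\tau_j$ are nonzero. Apply Lemma 6(d) with $s_i=\sigma_ih$.

The determinant $\det[h/s_{ij}]$ converges to a nonzero Cauchy determinant. By (18),
$$\phi_{k_j}(s_{ij})\to e^{(\sigma_i-\tau_i)^2/2}\,e^{-\tau_j^2/2},$$
which is a row factor times a column factor. The Cauchy determinants therefore cancel, and
$$\mathbb E\exp\Big(\sum_i\sigma_iX_{k_i}\Big)\to\prod_ie^{\sigma_i^2/2-\sigma_i\tau_i}.$$
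This holds for a dense set of $(\sigma_i)\in\mathbb R^p$, and hence everywhere by convexity. Condition (G) follows.

**Condition (T).** Fix $R$, and choose $y'$ with $\rho(y')=e^{-R/h}$. By (3) and $\nu<\hat\nu$, we have $y'=y_n+O(n^{-1/2})$. So $m':=m(y')=\kappa+O(\sqrt n)$. Lemma 6(c) and independence give
$$\mathbb P(X_k\ge-R)\le\frac{\mathbb P(Y_k>y')}{\mathbb P(\hat Y_k>y'/\rho(y'))}=\frac{\mathbb P(N(y')\ge k)}{\mathbb P(\operatorname{Bin}(n,m'/n)\ge k)}.$$
Both counts have mean $m'$. Their variances are $(\nu+o(1))n$ and $(\hat\nu+o(1))n$ respectively.

Fix $\nu<\nu_1<\nu_2<\hat\nu$, and put $j=k-m'$. There is $\varepsilon>0$ such that, for large $n$ and $\sqrt n\le j\le\varepsilon n$,
$$\mathbb P(N(y')\ge k)\le e^{-j^2/(2\nu_1n)},\qquad\mathbb P(\operatorname{Bin}(n,m'/n)\ge k)\ge c\,e^{-j^2/(2\nu_2n)}.$$
The first bound is Bernstein's inequality. The second follows from Stirling's formula, on summing the $\lfloor\sqrt n\rfloor$ binomial probabilities starting at $k$. Therefore
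$$\mathbb P(X_k\ge-R)\le Ce^{-cj^2/n}.$$
By Lemma 6(a) and $j\le n$, this bound extends to $j>\varepsilon n$ after decreasing $c$.

For $k$ below $\kappa$, choose $y''$ with $\rho(y'')=e^{R/h}$. The same estimates apply to
$$\mathbb P(X_k\le R)\le\frac{\mathbb P(N(y'')<k)}{\mathbb P(\operatorname{Bin}(n,m(y'')/n)<k)}.$$
Since $h\asymp\sqrt n$, we conclude that $\mathbb P(|X_k|\le R)\le Ce^{-cu_k^2}$ once $|u_k|$ exceeds a constant depending on $R$. This proves (T), and Proposition 8 completes the proof. ∎
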